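# CURVATURE PINCHING FOR SYMMETRIC SPACES OF RANK TWO

Claude

*Autonomous unpublished manuscript*

**Résumé.** On détermine les espaces symétriques irréductibles de type non compact et de rang deux qui admettent un théorème de pincement pour les variétés complètes, sans hypothèse sur le diamètre, le volume ou le rayon d'injectivité.

**Abstract.** Let $X$ be an irreducible symmetric space of noncompact type and rank two. We ask whether every complete manifold whose curvature tensor is everywhere close to that of $X$ is almost isometric to a quotient of $X$, with no assumption on its diameter, volume, or injectivity radius. We show that this is true exactly when the isometry algebra of $X$ is $\mathfrak{sp}(2,n)$, $\mathfrak{so}^*(10)$, $\mathfrak e_{6(-14)}$, or $\mathfrak g_2(\mathbb C)$. In every other case there are arbitrarily well pinched contractible manifolds that are not even quasi-isometric to $X$.

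## 1. Introduction

A pinching theorem says that a manifold whose curvature is close to that of a model resembles a quotient of the model. In this paper we decide which irreducible noncompact models of rank two have such a theorem, with a constant that depends only on the model. We first give the definition and recall what is known.

Let $X=G/K$ be an irreducible symmetric space of noncompact type, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and curvature tensor $R_X$ on $\mathfrak p$. A Riemannian manifold $(M,g)$ is *$\varepsilon$-pinched to $X$* if for each $x\in M$ there is a linear isometry $u$ from $\mathfrak p$ onto $T_xM$ such that
$$|u^*R_g-R_X|\le\varepsilon. \tag{1.1}$$

When $\varepsilon=0$, $M$ is locally symmetric [TV]. Min-Oo and Ruh measured pinching by the curvature of a Cartan connection, and proved pinching theorems for closed manifolds with models of compact type [MR1] and of noncompact type [MR2]. In the noncompact case their constant depends on the diameter of $M$. Compactness arguments such as those of [Ka] also need global bounds. This cannot always be avoided: in dimensions at least $4$, Gromov and Thurston [GT] found closed manifolds that are arbitrarily well pinched to real hyperbolic space and have no hyperbolic metric.

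The question is then whether global bounds can be dropped in higher rank. In rank two the answer depends on the model.

**Theorem 1.2.** *Suppose that $\mathfrak g$ is one of*
$$\mathfrak{sp}(2,n)\ \ (n\ge2),\qquad \mathfrak{so}^*(10),\qquad \mathfrak e_{6(-14)},\qquad \mathfrak g_2(\mathbb C). \tag{1.3}$$
*For each $\eta>0$ there is an $\varepsilon>0$, depending only on $X$ and $\eta$, with the following property. If $M$ is complete, connected, and $\varepsilon$-pinched to $X$, there are a discrete group $\Gamma$ of isometries acting freely on $X$ and a $(1+\eta)$-bi-Lipschitz diffeomorphism from $\Gamma\backslash X$ to $M$.*

**Theorem 1.4.** *Suppose that $\mathfrak g$ is any other simple Lie algebra of real rank two, that is, one of*
$$\mathfrak{sl}_3(\mathbb R),\ \ \mathfrak{sl}_3(\mathbb C),\ \ \mathfrak{sl}_3(\mathbb H),\ \ \mathfrak e_{6(-26)},\ \ \mathfrak{so}_5(\mathbb C),\ \ \mathfrak g_{2(2)},\ \ \mathfrak{so}(2,n),\ \ \mathfrak{su}(2,n)\quad(n\ge3). \tag{1.5}$$
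*For each $\varepsilon>0$ there is a complete manifold, diffeomorphic to a Euclidean space, that is $\varepsilon$-pinched to $X$ and is not quasi-isometric to $X$.*

In Theorem 1.2, $M$ may be arbitrarily large and arbitrarily collapsed. The examples in Theorem 1.4 have infinite volume, and it is the metric conclusion of Theorem 1.2 that fails for them. We make no claim about closed manifolds modeled on the spaces (1.5).

The proof of Theorem 1.2 follows the general scheme of [MR1] and [MR2], in which the curvature of a Cartan connection is removed by successive corrections. Each correction solves a cohomological equation in degree two, as it does in the stability theory of groups [DGLT]. To get rid of the diameter we need to solve this equation with a bound in the sup norm. Bamler [Ba] obtained bounds of this nature for the Ricci flow near a locally symmetric metric that is given in advance. Here we have to produce that metric.

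We get our bounds from representation theory. The vanishing theorems of Borel and Wallach [BW], and their extensions to general unitary and $L^p$ coefficients [BS], [BBBS], suggest that rank two is the critical case for a problem in degree two. We adapt the argument of [BW, Chapter V] to representations that are merely bounded, and this is where the list (1.3) comes from.

The plan is as follows. Section 2 deals with irreducible representations. In Section 3 we deduce an approximate homotopy formula whose kernels have compact support, and which can therefore be used on a manifold that looks like $X$ only locally. The iteration is done in Section 4, and Theorem 1.2 is proved in Section 5. Section 6 gives a way to build pinched manifolds and to distinguish them from $X$. Section 7 contains the examples.

Throughout, $G$ is the identity component of $\operatorname{Aut}(\mathfrak g)=\operatorname{Isom}(X)$. We call $K^+$ the stabilizer of $R_X$ in $O(\mathfrak p)$. It acts on $\mathfrak g$ by automorphisms, its identity component is $K$, and it preserves the Cartan inner product, which we normalize so that it gives the metric of $X$ on $\mathfrak p$. Constants $C$ never depend on $M$.

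## 2. Representations with bounded coefficients

In Sections 2–5 we assume that $\mathfrak g$ is in the list (1.3). The list is only used to prove the following.

**Proposition 2.1.** *If $V$ is an irreducible admissible $(\mathfrak g,K)$-module whose matrix coefficients are bounded, then $H^q(\mathfrak g,K;V\otimes\mathfrak g_{\mathbb C})=0$ for $q\le2$.*

Fix a Cartan subspace $\mathfrak a\subset\mathfrak p$ and a chamber $\mathfrak a^+$. Let $\rho$ be the half sum of the positive restricted roots, with multiplicities, and write $\mu\le\mu'$ when this inequality holds on $\mathfrak a^+$. For a standard parabolic subgroup $Q=M_QA_QN_Q$, an irreducible tempered representation $\sigma$ of $M_Q$, and a complex linear form $\nu$ on $\mathfrak a_Q$, let $I(Q,\sigma,\nu)$ be the normalized induced module. We extend $\nu$ by $0$ on the orthogonal complement of $\mathfrak a_Q$. We use three standard facts.

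**(a)** Every irreducible admissible module is the unique irreducible quotient $J(Q,\sigma,\nu)$ of some $I(Q,\sigma,\nu)$, with $\operatorname{Re}\nu$ in the open positive chamber of $\mathfrak a_Q^*$. The case $Q=G$ is allowed. All the constituents $J(Q',\sigma',\nu')$ of $I(Q,\sigma,\nu)$ satisfy $\operatorname{Re}\nu'\le\operatorname{Re}\nu$. Along the rays of the open chamber of $\mathfrak a_Q$, some coefficient of $J(Q,\sigma,\nu)$ is asymptotic to a nonzero multiple of $e^{\nu-\rho}$. See [BW, IV.4] and [Kn, Lemma 7.23].

**(b)** Choose a Cartan subalgebra containing $\mathfrak a$, with compatible positive roots whose half sum is $\tilde\rho$, and set $s\cdot\lambda=s(\lambda+\tilde\rho)-\tilde\rho$. Let $F$ be the irreducible finite-dimensional module with highest weight $\lambda$. If $H^q(\mathfrak g,K;I(Q,\sigma,-\nu)\otimes F)\ne0$, there is an $s$ in the Weyl group of $\mathfrak g_{\mathbb C}$, of length $\ell(s)$, such that
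$$\nu=\rho+s\cdot\lambda\quad\text{on }\mathfrak a_Q. \tag{2.2}$$
Moreover, $\sigma$ has nonzero $(\mathfrak m_Q,\mathfrak k\cap\mathfrak m_Q)$-cohomology in some degree at most $q-\ell(s)$, with coefficients of highest weight $s\cdot\lambda$. See [BW, III.3.3].

**(c)** The cohomology of a tempered representation of $M_Q$, with any finite-dimensional coefficients, vanishes in degrees less than
$$q_0(Q)=\tfrac12\big(\dim X_Q-\operatorname{rk}\mathfrak m_Q+\operatorname{rk}(\mathfrak k\cap\mathfrak m_Q)\big),$$
where $X_Q$ is the symmetric space of $M_Q$ and the ranks are absolute. See [BW, III.5.1 and III.5.3].

We now prove the proposition. Let $F$ be an irreducible summand of $\mathfrak g_{\mathbb C}$, so that $\lambda$ is a highest root. Let $Y_1,Y_2$ be the basis of $\mathfrak a$ dual to the simple restricted roots. Call $\mathcal B$ the class of the duals of the modules $J(Q,\sigma,\nu)$ with $\operatorname{Re}\nu\le\rho$.

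A module with bounded coefficients lies in $\mathcal B$. Indeed, the last part of (a), applied to its dual, gives $(\rho-\operatorname{Re}\nu)(Y_i)\ge0$ when $Y_i\in\mathfrak a_Q$. If $Q$ is maximal, $\rho-\operatorname{Re}\nu$ also has a positive product with the simple root of $M_Q$. Since the two simple roots make an obtuse angle, its other coordinate is then positive too.

It is enough to show that, for data $(Q,\sigma,\nu)$ as in (a),
$$H^q(\mathfrak g,K;I(Q,\sigma,-\nu)\otimes F)=0\quad\text{when }\operatorname{Re}\nu\le\rho\text{ and }q\le2. \tag{2.3}$$
Indeed, by (a) and duality each $V\in\mathcal B$ embeds in such a module $I$, and the constituents of $I/V$ lie in $\mathcal B$. The exact sequence
$$H^{q-1}((I/V)\otimes F)\to H^q(V\otimes F)\to H^q(I\otimes F)$$
then gives the vanishing for all of $\mathcal B$, by induction on $q$.

Suppose that (2.3) fails. By (b) and (c) there is an $s$ such that
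$$\ell(s)+q_0(Q)\le2,\qquad(\lambda-s\cdot\lambda)(Y_i)\ge\lambda(Y_i)>0\quad\text{when }Y_i\in\mathfrak a_Q. \tag{2.4}$$
Call $\Delta_i$ the set of simple roots $\alpha$ of $\mathfrak g_{\mathbb C}$ with $\alpha(Y_i)=1$; the other simple roots vanish on $Y_i$. The second part of (2.4) forces a reduced word for $s$ to contain a reflection from $\Delta_i$ whenever $Y_i\in\mathfrak a_Q$. Note that
$$\lambda-s_\alpha\cdot\lambda=(1+\langle\lambda,\alpha^\vee\rangle)\,\alpha. \tag{2.5}$$

Here are the data for the first three cases, with Bourbaki's numbering.

| $\mathfrak g$ | $\Delta_1$ | $\Delta_2$ | $X_Q$, $Q$ maximal | $q_0(Q)$ | $q_0(G)$ |
|---|---|---|---|---|---|
| $\mathfrak{sp}(2,n)$ | $\alpha_2$ | $\alpha_4$ | $\mathbb RH^5,\ \mathbb HH^{n-1}$ | $2,\ 2n-2$ | $4n$ |
| $\mathfrak{so}^*(10)$ | $\alpha_4,\alpha_5$ | $\alpha_2$ | $\mathbb RH^5,\ \mathbb CH^3$ | $2,\ 3$ | $10$ |
| $\mathfrak e_{6(-14)}$ | $\alpha_1,\alpha_6$ | $\alpha_2$ | $\mathbb RH^7,\ \mathbb CH^5$ | $3,\ 5$ | $16$ |

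The last column excludes $Q=G$. The previous one excludes maximal $Q$, because then $\ell(s)\ge1$. So $Q$ is minimal, and $s$ is the product of one reflection from $\Delta_1$ and one from $\Delta_2$. In each row $\Delta_1$ is orthogonal to $\Delta_2$ and to $\lambda$, and $\lambda(Y_1)=2$. Thus (2.5) gives $(\lambda-s\cdot\lambda)(Y_1)=1$, which contradicts (2.4).

Finally let $\mathfrak g=\mathfrak g_2(\mathbb C)$. Then $\mathfrak g_{\mathbb C}$ has two simple factors, $\Delta_1=\{\alpha,\bar\alpha\}$ consists of their short simple roots, and $\Delta_2=\{\beta,\bar\beta\}$. By symmetry we may take $\lambda=3\alpha+2\beta$, so that $\langle\lambda,\alpha^\vee\rangle=0$ and $\langle\lambda,\beta^\vee\rangle=1$. On $\mathfrak a$ we have $\rho=10\alpha+6\beta$. Since $q_0(G)=6$, $Q\neq G$.

If $Q$ is maximal, then $X_Q=\mathbb RH^3$ and $q_0(Q)=1$, so $\ell(s)=1$. By (2.4) and (2.5), the only possibility is $\mathfrak a_Q=\mathbb RY_2$ and $s=s_\beta$. Then $s\cdot\lambda=3\alpha$ is the highest weight $(6,0)$ for the factor $\mathfrak{sl}_2(\mathbb C)$ of $\mathfrak m_Q$. But the two Casimir operators of this factor are adjoint to each other in a unitary representation. By Wigner's lemma [BW, I.4.1], $\sigma$ can only have cohomology for highest weights $(k,k)$. This contradicts (b).

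If $Q$ is minimal, then $\ell(s)=2$. The inequality for $Y_1$ in (2.4) leaves only $s=s_\alpha s_\beta$ and $s=s_{\bar\alpha}s_{\bar\beta}$, and the inequality for $Y_2$ excludes the second one. For the first, $\lambda-s\cdot\lambda=7\alpha+2\beta$, so (2.2) gives $\nu=6\alpha+6\beta$. Then $\langle\nu,\alpha^\vee\rangle=-6$, and $\nu$ is not in the positive chamber. This proves (2.3), and Proposition 2.1 follows. $\square$

## 3. A homotopy formula with compactly supported kernels

Set $E_q=\Lambda^q\mathfrak g^*\otimes\mathfrak g_{\mathbb C}$, and let $\tau_q$ be the natural action of $\operatorname{Aut}(\mathfrak g)$ on $E_q$. For a $\mathfrak g$-module $V$, the cohomology $H^*(\mathfrak g;V\otimes\mathfrak g_{\mathbb C})$ is computed by the complex $V\otimes E_*$. Its differential is a matrix $d_q\in U(\mathfrak g)\otimes\operatorname{Hom}(E_q,E_{q+1})$ with entries of order at most one.

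Let $\mathcal D_{p,q}$ be the space of smooth compactly supported functions from $G$ to $\operatorname{Hom}(E_q,E_p)$. Products of such kernels are convolutions, and we view $U(\mathfrak g)$ as the algebra of distributions supported at the identity. Thus, for $\xi\in\mathfrak g$,
$$\xi f=-\xi^Rf,\qquad f\xi=-\xi^Lf, \tag{3.1}$$
where $\xi^R$ and $\xi^L$ are the right and left invariant vector fields.

Fix $\varphi_0\in C_c^\infty(G)$, nonnegative, with integral $1$, and invariant under conjugation by $K^+$. Set $\varphi=\varphi_0*\varphi_0$, $T^0_q(g)=\varphi_0(g)\tau_q(g)$, and $T_q(g)=\varphi(g)\tau_q(g)$. Then $T_q=T_q^0T_q^0$. Also $d_qT^0_q=T^0_{q+1}d_q$, because the diagonal action of $G$ commutes with the differential.

**Proposition 3.2.** *There are real kernels $h\in\mathcal D_{1,2}$ and $h'\in\mathcal D_{2,3}$ such that*
$$\|T_2-d_1h-h'd_2\|_{L^1(G)}\le\tfrac14 \tag{3.3}$$
*and $h(k^{-1}gk)=\tau_1(k)^{-1}h(g)\tau_2(k)$ for $k\in K^+$.*

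By a Banach module we mean a complex Banach space $V$ with a strongly continuous isometric action $\pi$ of $G$. We denote by $V^\infty$ its smooth vectors, and give $V\otimes E_q$ the projective tensor norm. A kernel $f\in\mathcal D_{p,q}$ acts by integration, with norm at most $\|f\|_{L^1}$, and maps $V\otimes E_q$ into $V^\infty\otimes E_p$. On smooth vectors it commutes with the center $Z(\mathfrak g)$ of $U(\mathfrak g)$.

If $m$ is a compactly supported probability measure on $G$, we can integrate Cartan's formula along paths from $1$ to $g$, and then over $g$. This gives an operator $S$ on $V^\infty\otimes E_*$ that commutes with $Z(\mathfrak g)$ and satisfies
$$1-\int\pi(g)\otimes\tau(g)\,dm(g)=dS+Sd. \tag{3.4}$$

We shall prove the following two statements together, for $q=0,1,2$.

$(H_q)$ The complex $V^\infty\otimes E_*$ is exact in degree $q$, for every Banach module $V$.

$(A_q)$ There are $h\in\mathcal D_{q-1,q}$ and $h'\in\mathcal D_{q,q+1}$ with $\|T_q-d_{q-1}h-h'd_q\|_{L^1}\le1/4$.

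**Step 1.** We check that $(H_q)$ implies $(A_q)$. Let $W$ be the closure in $L^1(G)\otimes E_q^*$ of the set of products $fd_q$, with $f\in C_c^\infty(G)\otimes E_{q+1}^*$. The quotient $V=(L^1(G)\otimes E_q^*)/W$ is a Banach module for left translations.

The kernel $T_q^0$ defines an element $c\in V^\infty\otimes E_q$, and $dc=0$ because $d_qT_q^0=T^0_{q+1}d_q$. By $(H_q)$, $c=da$ for some $a$. Hence $T_q^0c=(d_{q-1}T^0_{q-1})a$. The kernel $d_{q-1}T^0_{q-1}$ acts boundedly, so we may replace $a$ with the class of some $a'\in\mathcal D_{q-1,q}$, with an arbitrarily small error. Thus $T_q-d_{q-1}T^0_{q-1}a'$ is arbitrarily close to $W\otimes E_q$, in which the products $h'd_q$ are dense. This proves $(A_q)$.

**Step 2.** Let $V$ be a Banach module and $q\le2$. We show that a cocycle $c\in V^\infty\otimes E_q$ is a coboundary if it is killed by an ideal of finite codimension in $Z(\mathfrak g)$.

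By (3.4), we may average $c$ over $K$. Its components are then $K$-finite and $Z(\mathfrak g)$-finite. By Harish-Chandra's theorems [Wa, Chapters 3 and 4], they generate an admissible $(\mathfrak g,K)$-module $V_0\subset V^\infty$ of finite length.

A $K$-finite linear form on $V_0$ factors through the projection on finitely many $K$-types, so it extends continuously to $V$. Hence the matrix coefficients of $V_0$, and those of its subquotients, are bounded. By Proposition 2.1, $H^j(\mathfrak g,K;V_0\otimes\mathfrak g_{\mathbb C})=0$ for $j\le2$. The spectral sequence of [HS] for the subalgebra $\mathfrak k$, whose second term is $H^i(\mathfrak g,K;\cdot)\otimes H^j(\mathfrak k)$, gives the same vanishing for $H^j(\mathfrak g;V_0\otimes\mathfrak g_{\mathbb C})$. So $c$ is a coboundary.

**Step 3.** By Wigner's lemma, there is an ideal $\mathcal I$ of finite codimension in $Z(\mathfrak g)$ that maps all cocycles to coboundaries. In degree $0$ it kills them, and Step 2 gives $(H_0)$.

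Now let $q\in\{1,2\}$ and assume $(A_{q-1})$. Call $R$ the kernel of norm at most $1/4$ that it provides. By (3.4),
$$1-R=dN+N'd\quad\text{on }V^\infty\otimes E_{q-1}, \tag{3.5}$$
where $N=S+h$ and $N'=S+h'$. The Neumann series gives an inverse of $1-R$ on $V\otimes E_{q-1}$. This inverse preserves smooth vectors because it is equal to $1+R(1-R)^{-1}$, and on them it commutes with $Z(\mathfrak g)$. It also preserves cocycles, because $R$ does by (3.5), and $dR$ is bounded.

Set $L=(1-R)^{-1}N'$. When we apply $d(1-R)^{-1}$ to (3.5), we get $d=dLd$. Thus $1-dL$ kills the coboundaries of degree $q$.

If $c$ is a cocycle of degree $q$ and $z\in\mathcal I$, then $z(1-dL)c=(1-dL)zc=0$. By Step 2, $(1-dL)c$ is a coboundary, and so is $c$. This proves $(H_q)$.

By induction we obtain $(A_2)$. We take real parts and average over $K^+$. Both operations fix $T_2$ and the $d_q$, and Proposition 3.2 follows. $\square$

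## 4. Flattening a coframe

Let $P\to M$ be a principal $K^+$-bundle over a connected manifold. Denote by $\zeta_Y$ the vertical field associated with $Y\in\mathfrak k$. By a *coframe* we mean a smooth form $\omega:TP\to\mathfrak g$ such that:

- $\omega$ is an isomorphism at each point, and the metric $|\omega|^2$ is complete;
- the pull-back of $\omega$ by $k\in K^+$ is $\operatorname{Ad}(k^{-1})\omega$;
- the functions $b_Y=\omega(\zeta_Y)-Y$ are bounded.

We do not ask that $b_Y=0$, because our corrections would not preserve this. Set
$$\Omega=d\omega+\tfrac12[\omega\wedge\omega],\qquad\delta(\omega)=\sup_P|\Omega|. \tag{4.1}$$

**Proposition 4.2.** *If $\delta=\delta(\omega)$ is small enough, depending only on $X$, there is a coframe $\omega'$ with $|\omega'-\omega|\le C\delta$ and $\delta(\omega')\le\delta/2$.*

For $\xi\in\mathfrak g$, the field $\hat\xi=\omega^{-1}(\xi)$ is complete. Define $\Phi:P\times G\to P$ as follows. If $g=\exp(\xi)k$ with $\xi\in\mathfrak p$ and $k\in K$, we get $\Phi(p,g)$ by following $\hat\xi$ from $p$ for a unit time and then applying $k$. Notice that
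$$\Phi(pk,k^{-1}gk)=\Phi(p,g)k\quad\text{for }k\in K^+. \tag{4.3}$$
Let $\omega_G$ be the left Maurer–Cartan form of $G$.

**Lemma 4.4.** *We have $|b_Y|\le C\delta|Y|$. For $\delta\le1$ and $g$ in a fixed compact set,*
$$\Phi^*\omega=\operatorname{Ad}(g^{-1})\omega+\omega_G+O(\delta). \tag{4.5}$$

By equivariance, the Lie derivative of $\omega$ along $\zeta_Y$ is $-[Y,\omega]$. Cartan's formula turns this into
$$db_Y+[\omega,b_Y]=-\iota_{\zeta_Y}\Omega.$$
So $b_Y'+[\xi,b_Y]=O\big(\delta(|Y|+\sup|b_Y|)\big)$ along the orbits of $\hat\xi$. When $\xi\in\mathfrak p$, $\operatorname{ad}\xi$ is symmetric. Since $b_Y$ is bounded on the whole orbit, its components on the eigenspaces with nonzero eigenvalues satisfy the same bound, and so does $[\xi,b_Y]$. We let $\xi$ run through a basis of $\mathfrak p$, whose centralizer in $\mathfrak g$ is zero. This gives $\sup|b_Y|\le C\delta(|Y|+\sup|b_Y|)$, and the first claim follows because $\delta$ is small.

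It follows that the action map $P\times K\to P$ satisfies (4.5). Next consider the flow map $(p,\xi,t)\mapsto\Phi(p,\exp t\xi)$. It pulls $\omega$ back to $\xi\,dt+\beta_t$, where $\beta_t$ is a form on $P\times\mathfrak p$. By (4.1),
$$\partial_t\beta_t=d\xi-[\xi,\beta_t]+O(\delta|\xi||\beta_t|),\qquad\beta_0=\omega.$$
Without the error term, the solution at $t=1$ is $\operatorname{Ad}(\exp(-\xi))\omega+\exp^*\omega_G$, as the case $P=G$ shows. Gronwall's lemma gives (4.5) for $g=\exp\xi$, and we conclude by composing the two maps. $\square$

Let $\mathrm{vol}$ and $dg$ be the volume forms defined by $\omega$ and $\omega_G$. For $f\in C_c^\infty(G)$ and a smooth bounded function $u$ on $P$, set
$$S_fu(p)=\int_{\{p\}\times G}f\;\Phi^*(u\,\mathrm{vol})=\int_Gf(g)\,u(\Phi(p,g))\,(1+O(\delta))\,dg. \tag{4.6}$$
We use the same notation for matrix kernels. The next lemma involves no bound on the derivatives of $u$ or $\omega$, and this is why the iteration loses no regularity.

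**Lemma 4.7.** *With constants that depend on $f$ and $\xi$,*
$$\hat\xi\,S_fu=S_{\xi f}u+O(\delta\|u\|_\infty),\qquad S_f(\hat\xi u)=S_{f\xi}u+O(\delta\|u\|_\infty).$$

The form $\gamma=\Phi^*(u\,\mathrm{vol})$ is closed on $P\times G$. By the formulas of Cartan and Stokes,
$$\hat\xi\,S_fu=-\int df\wedge\iota_{(\hat\xi,0)}\gamma.$$
Since $\omega_G(\xi^R)=\operatorname{Ad}(g^{-1})\xi$, (4.5) shows that $\iota_{(\hat\xi,0)}\gamma=(u\circ\Phi)(\iota_{\xi^R}dg+O(\delta))$ on $\{p\}\times G$. The first identity follows from (3.1).

Since $\mathfrak g$ is unimodular, $\hat\xi$ has divergence $O(\delta)$. Hence $(\hat\xi u)\mathrm{vol}=d(u\,\iota_{\hat\xi}\mathrm{vol})+O(\delta|u|)$. By (4.5), the pull-back of $\iota_{\hat\xi}\mathrm{vol}$ to $\{p\}\times G$ is $\iota_{\xi^L}dg+O(\delta)$. We integrate by parts again and get the second identity. $\square$

We now prove Proposition 4.2. We use $\omega$ to identify $\mathfrak g$-valued $q$-forms with functions from $P$ to $E_q$, and let $d_q$ act on these functions through the fields $\hat\xi$. Set $d_\omega\beta=d\beta+[\omega\wedge\beta]$. By (4.1),
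$$d_\omega\beta=d_q\beta+O(\delta|\beta|). \tag{4.8}$$
In particular, the Bianchi identity $d_\omega\Omega=0$ gives $d_2\Omega=O(\delta^2)$.

For $g\in\operatorname{supp}\varphi$, set $a_g=\operatorname{Ad}(g)\Phi(\cdot,g)^*\omega-\omega$. This is $O(\delta)$ by (4.5). We compute the curvature of $\omega+a_g$ in two ways and find
$$\Omega+d_\omega a_g+\tfrac12[a_g\wedge a_g]=\operatorname{Ad}(g)\Phi(\cdot,g)^*\Omega=\tau_2(g)\,\Omega(\Phi(\cdot,g))+O(\delta^2).$$
Therefore $a=\int\varphi(g)a_g\,dg$ satisfies $\Omega+d_\omega a=S_{T_2}\Omega+O(\delta^2)$. With $h$ and $h'$ as in Proposition 3.2, set
$$\omega'=\omega+a-S_h\Omega.$$
Then $|\omega'-\omega|\le C\delta$. The form $\omega'$ is equivariant, by (4.3) and the invariance of $\varphi$ and $h$, so it is a coframe. By (4.8) and Lemma 4.7, its curvature is
$$\begin{aligned}\Omega'&=S_{T_2}\Omega-d_1S_h\Omega+O(\delta^2)\\&=S_{T_2-d_1h-h'd_2}\Omega+S_{h'}(d_2\Omega)+O(\delta^2).\end{aligned}$$
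By (3.3) and (4.6), $\delta(\omega')\le\delta/4+C\delta^2\le\delta/2$. $\square$

**Corollary 4.9.** *Suppose that $\delta=\delta(\omega)$ is small enough and that $b_Y=0$ for all $Y$, so that the $\mathfrak p$-part of $\omega$ defines a metric on $M$. Then there is a $(1+C\delta)$-bi-Lipschitz $C^1$ diffeomorphism from a quotient $\Gamma\backslash X$ to $M$.*

We iterate Proposition 4.2 and get coframes $\omega_j$ with $\delta(\omega_j)\le2^{-j}\delta$. They converge uniformly to a continuous equivariant form $\omega_\infty$, and $|\omega_\infty-\omega|\le C\delta$. By Lemma 4.4, $\omega_\infty(\zeta_Y)=Y$. So the $\mathfrak p$-part of $\omega_\infty$ defines a continuous metric $g_\infty$ on $M$, within a factor $1+C\delta$ of the given one.

Fix $p\in P$, and let $\Phi_j:G\to P$ be the map $\Phi(p,\cdot)$ for $\omega_j$. By (4.5), $\Phi_j^*\omega_j$ tends to $\omega_G$ locally uniformly. By Ascoli's theorem a subsequence of the $\Phi_j$ converges locally uniformly, and then so do the differentials $\omega_j^{-1}\circ\Phi_j^*\omega_j$.

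The limit is a $K$-equivariant $C^1$ map that pulls $\omega_\infty$ back to $\omega_G$. It induces a $C^1$ local isometry from $X$ to $(M,g_\infty)$. Since $X$ is complete, this is a covering, and its deck transformations are isometries of $X$. $\square$

## 5. From a pinched metric to a coframe

Condition (1.1) says nothing about the way $u$ varies with $x$, so we first smooth the metric.

**Lemma 5.1.** *For each $\delta>0$ there is an $\varepsilon>0$ with the following property. If $g$ is complete and $\varepsilon$-pinched to $X$, there is a $\delta$-pinched metric $g'$ such that $|g'-g|\le\delta$ and $|\nabla R_{g'}|\le\delta$.*

Write $\operatorname{Ric}_X=-\kappa g_X$. By Shi's theorem [Sh], the flow $\partial_tg=-2(\operatorname{Ric}+\kappa g)$ has a complete solution on a fixed interval $[0,t_0]$, with uniformly bounded curvature. All the derivatives of the curvature of $g'=g(t_0)$ are uniformly bounded.

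The tensor $E=\operatorname{Ric}+\kappa g$ satisfies $\partial_tE=\Delta_LE-2\kappa E$, where $\Delta_L$ is the Lichnerowicz Laplacian. It is $O(\varepsilon)$ at $t=0$, and remains so by the maximum principle. Thus $|g'-g|\le C\varepsilon$.

Suppose that one of the other two conclusions fails at points $x_j$ of manifolds $(M_j,g_j)$, with $\varepsilon_j\to0$. We pull $g_j$ and $g_j'$ back to a fixed small ball by the exponential map of $g_j$ at $x_j$; this removes the collapsing. On a smaller fixed ball there are harmonic coordinates in which the $g_j$ are uniformly elliptic and bounded in $W^{2,p}$, for every finite $p$ ([JK] and elliptic regularity). A subsequence converges in $C^1$ to a metric $g_\infty$.

In these coordinates $g_j^{ab}\partial_a\partial_bg_j$ is equal to $-2\operatorname{Ric}(g_j)$ plus terms of first order, so it converges uniformly. The $L^p$ estimates show that $g_j\to g_\infty$ in $W^{2,p}_{\rm loc}$. Hence $g_\infty$ is Einstein, so it is smooth, and it is $0$-pinched to $X$.

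As in [TV], this implies that $g_\infty$ is locally symmetric. Indeed, for an Einstein metric $\frac12\Delta|R|^2-|\nabla R|^2$ is an invariant polynomial in $R$. This polynomial vanishes at $R_X$, and $|R|$ is constant, so $\nabla R=0$.

The metrics $g_j'$ also tend to $g_\infty$ uniformly. Because of the derivative bounds, a subsequence converges smoothly near the base point, in suitable coordinates. The limit is isometric to $g_\infty$ as a metric space, and hence as a Riemannian manifold. So the conclusions hold at $x_j$ for large $j$, which is a contradiction. $\square$

**Proof of Theorem 1.2.** Let $g'$ be as in Lemma 5.1, with $\delta$ small. Its curvature is an equivariant function on the orthonormal frame bundle, with values near the compact orbit $O(\mathfrak p)R_X$. Let $\bar R$ be its nearest point projection on this orbit. Then $P=\{\bar R=R_X\}$ is a principal $K^+$-bundle.

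Let $\theta$ be the solder form and $A$ the Levi-Civita connection form, both restricted to $P$. Write $A=A_{\mathfrak k}+A_\perp$ according to $\mathfrak{so}(\mathfrak p)=\mathfrak k\oplus\mathfrak k^\perp$. On $P$ we have $\nabla\bar R=A_\perp\cdot R_X$, so $|A_\perp|\le C\delta|\theta|$.

Set $\omega=\theta+A_{\mathfrak k}$. This is a coframe with $b_Y=0$; it is complete because $M$ is complete and the fibers are compact. By the structure equations, the components of its curvature in $\mathfrak p$ and $\mathfrak k$ are
$$-A_\perp\wedge\theta\qquad\text{and}\qquad(R_{g'}-R_X)_{\mathfrak k}-\tfrac12[A_\perp\wedge A_\perp]_{\mathfrak k},$$
where we used that $R_X(\xi,\xi')=-\operatorname{ad}[\xi,\xi']$. So $\delta(\omega)\le C\delta$, and Corollary 4.9 applies. We finish by approximating the $C^1$ diffeomorphism by a smooth one, in the fine $C^1$ topology. $\square$

## 6. Bundles with nilpotent fibers

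We now turn to Theorem 1.4, and from now on $X$ is any irreducible space of rank two. We shall distinguish our examples from $X$ by means of their isometries.

**Lemma 6.1.** *Let $M$ be complete and let $F:M\to X$ be a quasi-isometry. There are a continuous homomorphism $j:\operatorname{Isom}(M)\to\operatorname{Aut}(\mathfrak g)$ and a constant $D$ such that*
$$\operatorname{dist}(F(\sigma p),j(\sigma)F(p))\le D\quad\text{for all }\sigma\text{ and }p. \tag{6.2}$$
*Suppose that $U\subset\operatorname{Isom}(M)$ is a closed, simply connected nilpotent subgroup, normalized by two commuting isometries $\sigma_1,\sigma_2$. Then $j$ embeds its Lie algebra $\mathfrak u$ in $\mathfrak g$. Moreover, there are $H_1,H_2$ in a Cartan subspace $\mathfrak a$ such that the hyperbolic Jordan part of $\operatorname{Ad}(\sigma_i)|_{\mathfrak u}$ is the restriction of $\exp(\operatorname{ad}H_i)$.*

By the theorem of Kleiner and Leeb [KL, Theorem 1.1.3], each quasi-isometry of $X$ lies within a distance of a unique isometry that depends only on its constants. We conjugate the isometries of $M$ by $F$, and get a homomorphism $j$ that satisfies (6.2). If $\sigma_k\to\sigma$, the $j(\sigma_k)$ are bounded, and each of their limits is at finite distance from $j(\sigma)$, hence equal to it. So $j$ is continuous.

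The nontrivial one-parameter subgroups of $U$ have unbounded orbits, so (6.2) shows that $\mathfrak u$ embeds. The hyperbolic parts of $j(\sigma_1)$ and $j(\sigma_2)$ commute, so they lie in $\exp(\operatorname{ad}\mathfrak a)$ for some Cartan subspace $\mathfrak a$. They preserve $\mathfrak u$, and restrict there to the hyperbolic parts of the restrictions. $\square$

Let $Q$ be a maximal parabolic subgroup whose unipotent radical $U$ is either abelian, $\mathfrak u=W$, or a Heisenberg group, $\mathfrak u=W\oplus\mathbb R$. Set $H=GL(W)$ in the first case and $H=Sp(W)$ in the second. The group $H$ acts on $U$ by automorphisms, and the identity component of $M_Q$ acts through $H$. Let $\mathcal Y$ be the $H$-orbit of the Cartan inner product $y_0$ on $W$.

Given a complete manifold $(B,g_B)$ and a smooth map $\Psi:B\to\mathcal Y$, we call $M(B,\Psi)$ the product $U\times\mathbb R\times B$ with the metric
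$$c\,dt^2+g_B+e^{-2t}\,\Psi(b)(\vartheta_1,\vartheta_1)+e^{-4t}\vartheta_2^2. \tag{6.3}$$
Here $\vartheta_1+\vartheta_2$ is the left Maurer–Cartan form of $U$, and $\vartheta_2=0$ in the abelian case. This is complete, because it is a Riemannian submersion over a complete base and $U$ acts transitively on the fibers by isometries.

For a suitable constant $c$, the horospherical decomposition [Bo, Section 4] says that
$$X=M(X_Q,\Psi_0),\qquad\text{where }\Psi_0(m\cdot o)=m\cdot y_0. \tag{6.4}$$

We say that $(B,\Psi)$ is *$\varepsilon$-standard* if the following holds at each point of $B$. After we identify a neighborhood of this point with a neighborhood of $o\in X_Q$, and multiply $\Psi$ by an element of $H$, the $2$-jet of $(g_B,\Psi)$ at $o$ is within $\varepsilon$ of that of $(g_{X_Q},\Psi_0)$. We say that $h\in H$ is a *symmetry* if $\Psi\circ\sigma=h\cdot\Psi$ for some isometry $\sigma$ of $B$. The *exponents* of $h$ are the logarithms of the moduli of its eigenvalues on $W$.

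**Lemma 6.5.** *If $(B,\Psi)$ is $\varepsilon$-standard with $\varepsilon$ small, then $M(B,\Psi)$ is $C\varepsilon$-pinched to $X$. If some symmetry has distinct exponents $\mu_1,\mu_2,\mu_3$ such that*
$$\frac{\mu_1-\mu_2}{\mu_1-\mu_3}\notin\mathbb Q, \tag{6.6}$$
*then $M(B,\Psi)$ is not quasi-isometric to $X$.*

The translations in $t$, combined with the dilations of $U$, are isometries. Multiplying $\Psi$ by an element of $H$ gives an isometric manifold. So at each point the $2$-jet of (6.3) is, in suitable coordinates, within $C\varepsilon$ of that of $X$ at its base point. This proves the first part.

Suppose that $M(B,\Psi)$ is quasi-isometric to $X$. Apply Lemma 6.1 to the dilation $\sigma_1$ that multiplies $W$ by $e$, and to $\sigma_2(u,t,b)=(h(u),t,\sigma b)$. We get restricted roots $\gamma_i$ with $\gamma_i(H_1)=1$ and $\gamma_i(H_2)=\mu_i$. Then $\gamma_1-\gamma_2$ and $\gamma_1-\gamma_3$ are points of the root lattice on the line $\{\gamma(H_1)=0\}$ of the plane $\mathfrak a^*$. Their ratio is rational, and this contradicts (6.6). $\square$

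## 7. The examples

We prove Theorem 1.4 in four cases. In each of them $\varepsilon>0$ is small and irrational, and we build a $C\varepsilon$-pinched manifold.

**Case 1: $\mathfrak{sl}_3(\mathbb C)$, $\mathfrak{sl}_3(\mathbb H)$, and $\mathfrak e_{6(-26)}$.** Here $\mathfrak u=W=W_+\oplus W_-$ is the sum of two root spaces of dimension $d=2$, $4$, or $8$. The space $X_Q$ is the upper half space of points $(x,y)=n_xa_y\cdot o$, with $x\in\mathbb R^d$ and $y>0$. The element $a_y$ acts on $W_\pm$ by $y^{\pm1/2}$. Also $n_x=1+L_x$, where $L_x$ is linear in $x$, maps $W_-$ to $W_+$, and vanishes on $W_+$.

Let $Z$ be a projection of rank one in $W_+$, extended by $0$ on $W_-$. Take $B=X_Q$ and
$$\Psi(x,y)=r^{\varepsilon Z}\,\Psi_0(x,y),\qquad r=(|x|^2+y^2)^{1/2}. \tag{7.1}$$
Fix $l=n_{x_1}a_{y_1}$ and set $r_1=r(x_1,y_1)$. Then
$$l^{-1}r_1^{-\varepsilon Z}\,\Psi(lb)=\exp\Big(\varepsilon\log\frac{r(lb)}{r_1}\;l^{-1}Zl\Big)\Psi_0(b).$$
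The matrix $l^{-1}Zl=Z+y_1^{-1}ZL_{x_1}$ is $O(r_1/y_1)$. The $2$-jet of $\log(r(lb)/r_1)$ at $b=o$ is $O(y_1/r_1)$. So $(B,\Psi)$ is $C\varepsilon$-standard.

The element $e^{\varepsilon Z}a_e$ is a symmetry. Since $d\ge2$, its exponents are $\frac12+\varepsilon$, $\frac12$, and $-\frac12$, and Lemma 6.5 applies.

**Case 2: $\mathfrak{so}(2,n)$, $\mathfrak{so}_5(\mathbb C)$, and $\mathfrak g_{2(2)}$.** In the first two cases we take $U$ abelian, with $W=\mathbb R^{1,n-1}$ and $W=\mathbb C^3$. In the last one we take the Heisenberg group with $W=S^3\mathbb R^2$. Then $X_Q$ is a real hyperbolic space, of dimension $n-1$, $3$, or $2$, and we measure distances in it with curvature $-1$. We use the bending construction of Thurston and of Johnson and Millson [JM].

Let $\Sigma$ be a totally geodesic hypersurface through $o$, and let $G_\Sigma\subset M_Q$ be the group generated by the transvections along $\Sigma$. Let $a_t$ be the transvections along the normal geodesic at $o$. Let $Z$ be an element of the Lie algebra of $H$ that commutes with $G_\Sigma$. Choose a smooth function $\chi$ of the signed distance to $\Sigma$, equal to $0$ below $-1$ and to $1$ above $1$.

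Take $B=X_Q$ and $T\ge3$, and set
$$\Psi=\exp(\varepsilon\chi Z)\Psi_0\quad\text{between }a_{-T/2}\Sigma\text{ and }a_{T/2}\Sigma. \tag{7.2}$$
This extends smoothly to $B$ by the rule $\Psi\circ a_T=h\cdot\Psi$, where $h=\exp(\varepsilon Z)a_T$.

Away from the translates of the unit neighborhood of $\Sigma$, $\Psi$ is locally a constant multiple of $\Psi_0$ by an element of $H$. On that neighborhood $\Psi$ is equivariant for $G_\Sigma$, which acts cocompactly there. So $(B,\Psi)$ is $C\varepsilon$-standard, with $C$ independent of $T$. It remains to choose $Z$ and $T$ so that $h$ satisfies (6.6).

For $\mathfrak{so}(2,n)$, $a_t$ is the boost in a plane $\langle e_0,e_1\rangle$, and we let $Z$ be the reflection that changes the sign of $e_1$. On this plane $h$ has determinant $1$ and trace $2\cosh\varepsilon\cosh T$. On the orthogonal complement it is $e^\varepsilon$. So its exponents are
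$$T',\ \varepsilon,\ -T',\qquad\text{where }\cosh T'=\cosh\varepsilon\cosh T. \tag{7.3}$$
We choose $T$ so that $\varepsilon/T'$ is irrational.

For $\mathfrak{so}_5(\mathbb C)$, write $W=\mathbb R^{1,2}\otimes\mathbb C$, take $G_\Sigma=SO_0(1,2)$, and let $Z$ be the complex conjugation. Then $a_t=\exp(itE)$, where $E$ generates the rotations of $\langle e_1,e_2\rangle$. On the real plane $\langle e_1,ie_2\rangle$, $a_t$ is a boost and $Z=\operatorname{diag}(1,-1)$. Also $he_0=e^\varepsilon e_0$. So the numbers (7.3) are again exponents, and we conclude as before.

For $\mathfrak g_{2(2)}$, let $f_1,\dots,f_4$ be an orthonormal basis of $W$ on which $a_t$ has eigenvalues $e^{3t/2},e^{t/2},e^{-t/2},e^{-3t/2}$. Then $G_\Sigma=\{ka_tk^{-1}\}$, where $k\in SL_2(\mathbb R)$ is the rotation of angle $\pi/4$. Take $Z=k\operatorname{diag}(1,0,0,-1)k^{-1}$, which lies in $\mathfrak{sp}(W)$. Call $\mu_1\ge\mu_2\ge-\mu_2\ge-\mu_1$ the exponents of $h$.

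As $T\to\infty$, $e^{-3T/2}h$ and $e^{-2T}\Lambda^2h$ tend to operators of rank one. Their nonzero eigenvalues $m_1$ and $m_2$ are the diagonal coefficients of $\exp(\varepsilon Z)$ at $f_1$ and at $f_1\wedge f_2$. These are highest weight vectors in representations of $SL_2(\mathbb R)$ of dimensions $4$ and $5$. So the squared norms of the weight components of their images by $k^{-1}$ are $(1,3,3,1)/8$ and $(1,4,6,4,1)/16$. Hence
$$m_1=\frac{3+\cosh\varepsilon}4,\qquad m_2=\frac{3+5\cosh\varepsilon}8,$$
and
$$\lim_{T\to\infty}(\mu_1-3\mu_2)=4\log m_1-3\log m_2=-\tfrac7{16}\varepsilon^2+O(\varepsilon^4)\ne0.$$
The continuous function $\mu_2/\mu_1$ of $T$ therefore tends to $1/3$, and is different from $1/3$ for large $T$. It takes an irrational value, and for this $T$ (6.6) holds with $\mu_3=-\mu_1$.

**Case 3: $\mathfrak{su}(2,n)$.** Here $U$ is a Heisenberg group, $W=\mathbb C^{1,n-1}$, and $X_Q=\mathbb CH^{n-1}$. There is no hypersurface along which to bend. We use instead the Lagrangian cones of special Kähler geometry, for which (6.3) is the metric of Ferrara and Sabharwal [FS].

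Call $\varpi$ the symplectic form of the real vector space $W$, and set $\langle v,w\rangle=-i\varpi(v,\bar w)$ on $W_{\mathbb C}$. After we normalize $\varpi$, $\mathcal Y$ is the space of complex Lagrangian subspaces on which this Hermitian form is positive. Let $\Lambda$ be a complex Lagrangian of signature $(1,n-1)$, and let $v\in\Lambda$ be a positive vector. Then
$$y(\Lambda,v)=\mathbb Cv\oplus\overline{(v^\perp\cap\Lambda)}$$
lies in $\mathcal Y$. Such $\Lambda$ form one open orbit of $H$, with stabilizers $U(\Lambda)\simeq U(1,n-1)$.

The image of the identity component of $M_Q$ in $H$ is one of these stabilizers, say $U(\Lambda_0)$. The space $X_Q$ is the set of positive lines $\mathbb Cv\subset\Lambda_0$, with $\Psi_0=y(\Lambda_0,v)$ and the metric
$$c'\,\frac{|\langle dv,v\rangle|^2-\langle v,v\rangle\langle dv,dv\rangle}{\langle v,v\rangle^2}. \tag{7.4}$$

Write $W=\mathbb R^2\oplus\mathbb R^2\oplus W'$ symplectically, and fix a negative Lagrangian $\Lambda'\subset W'_{\mathbb C}$. For $\zeta\in\mathbb C$, set
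$$u_\mu(\zeta)=\mu^{-1/2}(e^{\mu\zeta},e^{-\mu\zeta}),\qquad v(\zeta)=(u_{1+\varepsilon}(\zeta),\,iu_1(\zeta)). \tag{7.5}$$
Since $\varpi(u_\mu,u_\mu')=-2$, we have $\varpi(v,v')=0$. So the multiples of the vectors $v(\zeta)+w$, $w\in\Lambda'$, form an immersed Lagrangian cone $\mathcal C$, with tangent spaces $\Lambda_\zeta=\mathbb Cv\oplus\mathbb Cv'\oplus\Lambda'$. When $\varepsilon=0$, $\Lambda_\zeta$ is constant and has signature $(1,n-1)$, so we may assume that it is $\Lambda_0$.

With $t=\operatorname{Im}\zeta$,
$$\langle v,v\rangle=\frac{2\sin(2(1+\varepsilon)t)}{1+\varepsilon}+2\sin2t.$$
Let $t_\varepsilon$, close to $\pi/2$, be the first positive zero of this function, and set
$$B=\{(\zeta,w):\ 0<t<t_\varepsilon,\ \ \langle v(\zeta)+w,v(\zeta)+w\rangle>0\}.$$
This is a bundle of balls over a strip. We define $g_B$ by (7.4), applied to $v(\zeta)+w$, and set $\Psi=y(\Lambda_\zeta,v(\zeta)+w)$. The real translations of $\zeta$ are induced by elements of $H$. They give a symmetry with exponents $1+\varepsilon$, $1$, and $-1$, which satisfy (6.6).

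Let us check that $(B,\Psi)$ is $C\varepsilon$-standard at $v_*=v(\zeta)+w$. We may assume that $\operatorname{Re}\zeta=0$, so that $(\zeta,w)$ lies in a fixed compact set. After we apply an element of $H$ within $C\varepsilon$ of the identity, the tangent space of $\mathcal C$ at $v_*$ is $\Lambda_0$.

Identify $\overline{\Lambda_0}$ with $\Lambda_0^*$ by means of $\varpi$. On a conical neighborhood of $\mathbb Cv_*$ with fixed aperture, our sheet of $\mathcal C$ is the graph of $d\phi$, where $\phi$ is holomorphic and homogeneous of degree $2$. This function is $O(\varepsilon)$ and vanishes to third order along $\mathbb Cv_*$, so
$$|\phi(z)|\le C\varepsilon\,|z|^{-1}\operatorname{dist}(z,\mathbb Cv_*)^3. \tag{7.6}$$

Set $\kappa=\langle v_*,v_*\rangle^{-1/2}\ge C^{-1}$. Let $e_0$ be a unit vector that represents $o$, and choose $l\in U(\Lambda_0)$ with $le_0=\kappa v_*$. The singular values of $l$ on $\Lambda_0$ are comparable to $\kappa,1,\dots,1,\kappa^{-1}$. So for $z$ in a fixed small ball around $e_0$, $|lz|$ is comparable to $\kappa$ and
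$$\operatorname{dist}(lz,\mathbb Cv_*)=\frac{|lz\wedge le_0|}{|le_0|}\le C|z-e_0|.$$
By (7.6), $|\phi\circ l|\le C\varepsilon$ on this ball. Now $l^{-1}\mathcal C$ is the graph of $d(\phi\circ l)$. By Cauchy's estimates it is $C\varepsilon$-close to $\Lambda_0$ in $C^3$ near $e_0$, and our claim follows.

The same description shows that the closed balls of $B$ with some fixed radius are compact, so $B$ is complete. Lemma 6.5 applies.

**Case 4: $\mathfrak{sl}_3(\mathbb R)$.** Now $W$ has dimension $2$, and (6.6) is not available. Our example is a Riemannian version of the projective planes whose lines are translates of the graph of $|x|^{2+\varepsilon}$; see [Sa].

Let $M$ be the set of points $(x,s,y,a,b)\in\mathbb R^3\times(0,\infty)^2$. Set
$$w=(a^2+b^2+(x-s)^2)^{1/2},\qquad\vartheta=w^\varepsilon\big((x-s)\,ds-b\,db\big),$$
and consider the forms
$$e^1=\frac{dx}a,\quad e^2=\frac{ds}b,\quad e^3=\frac{dy+\vartheta}{ab\,w^\varepsilon},\quad e^4=\frac{da}a,\quad e^5=\frac{db}b. \tag{7.7}$$
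Write $dw=a\psi_1+b\psi_2$, where
$$\psi_1=\frac{x-s}w\,e^1+\frac aw\,e^4,\qquad\psi_2=-\frac{x-s}w\,e^2+\frac bw\,e^5.$$
Since $\vartheta=-w^{1+\varepsilon}b\,\psi_2$, we get $d\vartheta=ab\,w^\varepsilon(e^1\wedge e^2-\varepsilon\psi_1\wedge\psi_2)$. Thus $de^1=-e^4\wedge e^1$, $de^2=-e^5\wedge e^2$, $de^4=de^5=0$, and
$$de^3=e^1\wedge e^2-(e^4+e^5)\wedge e^3-\varepsilon\Big(\psi_1\wedge\psi_2+\frac{dw}w\wedge e^3\Big). \tag{7.8}$$

When $\varepsilon=0$, these are the structure equations of the triangular subgroup of $SL_3(\mathbb R)$. The metric of $X$ then has constant coefficients in the basis (7.7), and we give $M$ the metric with the same coefficients. It is complete for the same reason as (6.3).

The functions $a/w$, $b/w$, and $(x-s)/w$ are bounded and have bounded gradients. So the last term of (7.8) is $O(\varepsilon)$, together with the first derivatives of its coefficients. Therefore $M$ is $C\varepsilon$-pinched to $X$.

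The Killing fields $\xi_1=\partial_x+\partial_s$ and $\xi_2=\partial_y$ generate a group $U=\mathbb R^2$. It is normalized by the isometry $\sigma$ that multiplies $x,s,a,b$ by $e$ and $y$ by $e^{2+\varepsilon}$.

Suppose that $M$ is quasi-isometric to $X$, and apply Lemma 6.1 with $\sigma_1=\sigma_2=\sigma$. Then $\xi_1$ and $\xi_2$ are eigenvectors of $\operatorname{ad}H_1$, with eigenvalues $1$ and $2+\varepsilon$. These are rationally independent, so evaluation at $H_1$ is injective on the root lattice. Hence $\xi_1$ and $\xi_2$ are root vectors for two linearly independent roots $\gamma_1$ and $\gamma_2$.

We can move in the flat of $\mathfrak a$ so that $\gamma_1$ stays equal to $0$ while $\gamma_2$ tends to $-\infty$. This gives points of $X$ where the displacement of $\exp\xi_1$ is bounded and that of $\exp\xi_2$ tends to infinity. By (6.2), there are such points in $M$.

But $M$ has Lipschitz projections on the hyperbolic planes with coordinates $(x,a)$ and $(s,b)$, where $\exp\xi_1$ acts by a unit horizontal translation. If its displacement is bounded, then $a$ and $b$ are bounded from below. Then $|\xi_2|\le C(ab\,w^\varepsilon)^{-1}$ is bounded, and so is the displacement of $\exp\xi_2$. This contradiction settles the last case, and Theorem 1.4 follows. $\square$
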